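\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\PBord}{\mathrm{PBord}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\CAT}{\mathrm{CAT}}
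\newcommand{\rO}{\mathrm{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}

\title{Completing the Segal spaces of bordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the underlying $\infty$-groupoid of the fully extended bordism $(\infty,n)$-category, for every tangential structure. For $n\neq4$, completing the Segal space of smooth bordisms has the effect of replacing $\rO(n)$ by $\PL(n)$. In particular, the framed bordism category has as its space of objects the free $E_\infty$-monoid on $\PL(n)$. For $n=4$, the homotopy groups differ from the expected ones by a single group, which vanishes exactly when the smooth Schoenflies conjecture holds. As applications, we show that the cobordism hypothesis is false for topological manifolds in all dimensions $n\geq4$, and that the smooth cobordism hypothesis implies Lurie's prediction $\Aut(\Bord_n^{\fr})\simeq\PL(n)$ for $n\neq 4$.
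\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Higher categories of geometric origin usually come to us as iterated Segal spaces: one writes down a space of objects, a space of morphisms, and so on, and composition is some form of gluing. Such a presentation determines an $(\infty,n)$-category, but its space of objects need not be the underlying $\infty$-groupoid of that $(\infty,n)$-category. The two agree only after passing to the \emph{completion} of Rezk \cite{Rezk}, which turns invertible morphisms into paths. Since the completion is defined by a universal property, its effect on a given example can be hard to see.

For many purposes the completion can be left aside. Moser and Nuiten \cite{MN} constructed a model of $(\infty,1)$-categories in which all Segal spaces are fibrant, and Candeias and Guti\'errez \cite{CG} did the same for $\infty$-operads. One motivation given in \cite{MN} is that the underlying $\infty$-groupoid is hard to describe in several basic examples, the first of which is the bordism category. In that example, however, the underlying $\infty$-groupoid is of interest in its own right. According to the cobordism hypothesis \cite{LurieTFT}, the objects of the framed bordism category are its symmetric monoidal endofunctors. They therefore account for all natural symmetries of fully extended framed field theories.

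To fix notation, let $B\to B\rO(n)$ be a tangential structure. We write $\PBord_n^B$ for the $n$-fold Segal space of smooth bordisms with $B$-structure, and $\Bord_n^B$ for its completion. The objects of $\PBord_n^B$ are finite sets with a $B$-structure, so they form the space $\Sym(\fib(B\to B\rO(n)))$, where $\Sym(Y)=\coprod_r Y^r_{h\Sigma_r}$ is the free $E_\infty$-monoid on $Y$. It is well known that $\PBord_n^B$ fails to be complete in high dimensions, because of $h$-cobordisms \cite[Warning 2.2.8]{LurieTFT}. This leads to the following question.

\begin{question}
What is the space $\iota\Bord_n^B$ of objects of the completed bordism category?
\end{question}

The space obtained by \emph{inverting} all bordisms is known \cite{GMTW,BM,SP}. Our question concerns the space obtained by \emph{discarding} the non-invertible ones. Without extension to lower dimensions, this is the subject of the $h$-cobordism category studied by Raptis and Steimle \cite{RS}. In the fully extended case, Lurie states in \cite[Remark 2.4.30]{LurieTFT}, without proof, that $\PL(n)$ is the automorphism group of the framed bordism category for $n\neq4$, and that the case $n=4$ is tied to the Schoenflies conjecture. This statement underlies the role of $\PL(n)$ in the proposed theory of unitary higher categories \cite{Dagger}. The expected form of the answer is thus due to Lurie, but we know of no proof in the literature.

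In this paper, we answer the question for all tangential structures, without assuming the cobordism hypothesis. The following result is proven in Section~\ref{sec:main} as Theorem~\ref{thm:main}.

\begin{theoremA}\label{thmA}
Let $n\neq4$. For every $B\to B\rO(n)$, there is a natural equivalence of $E_\infty$-monoids
\[ \iota\Bord_n^B\simeq\Sym\big(\fib(B\to B\PL(n))\big). \]
In particular, the objects of the framed and of the unoriented bordism category form the spaces $\Sym(\PL(n))$ and $\Sym(\PL(n)/\rO(n))$. For topological manifolds, the same formula holds in all dimensions with $\Top(n)$ in place of $\PL(n)$.
\end{theoremA}

In dimension four, the answer involves the group $\mathfrak S$ of oriented smooth homotopy $4$-spheres that are invertible under connected sum. The next result is Theorem~\ref{thm:four}.

\begin{theoremA}
There is a $3$-connected space $X_4$ over $B\rO(4)$ with $\iota\Bord_4^B\simeq\Sym(B\times_{B\rO(4)}X_4)$, and
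\[ \pi_4X_4\cong\mathfrak S,\qquad \pi_kX_4\cong\pi_k(\PL(4)/\rO(4))\quad\text{for }k\geq5. \]
It has the homotopy groups of $\PL(4)/\rO(4)$ if and only if the smooth Schoenflies conjecture holds in dimension four.
\end{theoremA}

We give two applications, which appear as Theorems~\ref{thm:topCH} and~\ref{thm:aut}. The first is unconditional. The second is the only statement of the paper that assumes the cobordism hypothesis.

\begin{theoremA}
For every $n\geq4$, the framed bordism $(\infty,n)$-category of topological manifolds is not freely generated by the point as a fully dualizable object.
\end{theoremA}

\begin{theoremA}
Let $n\neq4$ and assume the cobordism hypothesis in dimension $n$. Then the group of symmetric monoidal automorphisms of $\Bord_n^{\fr}$ is equivalent to $\PL(n)$, as a group under $\rO(n)$.
\end{theoremA}

Let us indicate the method. Invertible bordisms are $h$-cobordisms, so those that start from a point are contractible manifolds. For topological manifolds, the Poincar\'e conjecture and the Alexander trick then show that completing does not change the objects. Consequently, forgetting a smooth structure while remembering its tangent bundle defines a map $\gamma$ from the component of the point in $\iota\Bord_n$ to $\Top(n)/\rO(n)$. The homotopy groups of this component can be read off from the uncompleted Segal space, and on them $\gamma$ is the map of classical smoothing theory. On $n$-fold loop spaces it is Morlet's equivalence. For $n\geq5$, it misses exactly the Kirby--Siebenmann class in degree three, because there is no exotic $3$-disc. This is how $\PL(n)$ appears, although no piecewise linear manifold enters the argument.

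\section{Segal spaces, bordisms, and smoothing theory}

This section collects the background that we need. In Section~\ref{sec:segal}, we explain how the space of objects of a completion is computed from the original Segal space. In Section~\ref{sec:bord}, we fix a model of the smooth and topological bordism categories. In Section~\ref{sec:smoothing}, we list the classical results on manifolds that we use.

Throughout, limits, colimits and fibers of spaces are meant in the homotopical sense, and we regard a space as a constant multisimplicial space. We write $I=[0,1]$.

\subsection{Completions of iterated Segal spaces}\label{sec:segal}

A \emph{$0$-fold Segal space} is a space. An \emph{$n$-fold Segal space} is a simplicial object $X$ in $(n-1)$-fold Segal spaces that satisfies the Segal condition and for which $X_0$ is a space. The points of $X_0$ are the \emph{objects}, or $0$-morphisms. For two objects $x,y$, we write $X(x,y)$ for the fiber of $X_1\to X_0\times X_0$. The \emph{$k$-morphisms} of $X$ are the $(k-1)$-morphisms of the various $X(x,y)$.

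\begin{defn}
Two points of a space are \emph{equivalent} if they lie in the same component, and a map of spaces is a \emph{Dwyer--Kan equivalence} if it is an equivalence. For $n$-fold Segal spaces with $n>0$, we proceed inductively.
\begin{enumerate}
\item A morphism $f\colon x\to y$ is \emph{invertible} if there is a $g\colon y\to x$ such that $gf$ and $fg$ are equivalent to the identities in $X(x,x)$ and $X(y,y)$. Two objects are \emph{equivalent} if there is an invertible morphism between them.
\item A map $F\colon X\to Y$ is a \emph{Dwyer--Kan equivalence} if each $X(x,y)\to Y(Fx,Fy)$ is one and every object of $Y$ is equivalent to some $Fx$.
\end{enumerate}
We let $X^\simeq\subseteq X$ consist of the multisimplices all of whose $k$-morphisms are invertible, for $1\leq k\leq n$. We call $X$ \emph{complete} if $X^\simeq$ is constant and all $X(x,y)$ are complete.
\end{defn}

For the following, see \cite[Theorem 1.2.13]{LurieGood} and \cite{BR}.

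\begin{theorem}\label{thm:completion}
The inclusion of complete $n$-fold Segal spaces has a left adjoint $X\mapsto\widehat X$. The maps that it inverts are the Dwyer--Kan equivalences. In particular, it preserves finite products, and $X\to\widehat X$ is a Dwyer--Kan equivalence.
\end{theorem}

\begin{notation}
We write $\iota X=\widehat X_0$. For an object $x$ and $1\leq k\leq n$, we write $\Aut^k(x)$ for the space of invertible $k$-morphisms of $X$ from the $(k-1)$-fold identity of $x$ to itself.
\end{notation}

\begin{lemma}\label{lem:iota}
Let $X$ be an $n$-fold Segal space.
\begin{enumerate}
\item The map $X^\simeq\to\iota X$ is a Dwyer--Kan equivalence, and exhibits $\iota X$ as the colimit of $X^\simeq$.
\item The natural map $\Aut^k(x)\to\Omega^k(\iota X,x)$ is an equivalence for $k=n$. For $k<n$, it is surjective on $\pi_0$ and identifies equivalent $k$-morphisms.
\item If $X\to Z$ is a Dwyer--Kan equivalence to a space, then all morphisms of $X$ are invertible, and $X\times_ZZ'\to Z'$ is a Dwyer--Kan equivalence for every map of spaces $Z'\to Z$.
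\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $n$, a Dwyer--Kan equivalence preserves and reflects both invertibility and equivalence of morphisms. This gives the first claim of (iii). It also shows that $X^\simeq\to\widehat X^\simeq$ is a Dwyer--Kan equivalence, whose target is the space $\iota X$ by completeness. Spaces are complete, so maps from $X^\simeq$ and from $\iota X$ into any space agree by Theorem~\ref{thm:completion}. This proves (i).

Passing $k$ times to endomorphisms, we obtain a Dwyer--Kan equivalence to $\Omega^k(\iota X,x)$ from an $(n-k)$-fold Segal space whose space of objects is $\Aut^k(x)$. This proves (ii).

For the second claim of (iii), the map $X_0\to Z$ is surjective on $\pi_0$, and hence so is its base change. On morphisms, the map in question is a base change of $X(x,y)\to Z(x,y)$ along a map of path spaces, so we conclude by induction.
\end{proof}

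We will construct our Segal spaces without degeneracies. This is justified by \cite[Theorem 1.1]{Haugseng}: forgetting the degeneracies identifies $n$-fold Segal spaces with the semisimplicial ones that admit quasi-units, and with the maps that preserve them. Here a \emph{quasi-unit} is a family of endomorphisms such that composing with it, on either side, is homotopic to the identity. Colimits are not affected by forgetting degeneracies.

\subsection{Segal spaces of bordisms}\label{sec:bord}

We now describe the bordism categories of \cite{LurieTFT,CS}, using product collars in the manner of \cite{BM,SP}. We treat smooth and topological manifolds together; compare \cite{GLK} for the latter. Let $\CAT$ be $\Diff$ or $\Top$, and let $B\CAT(n)$ be $B\rO(n)$ or $B\Top(n)$ accordingly. A \emph{manifold} in a Euclidean space is a smooth submanifold in the first case, and a subspace that is a topological manifold in the second.

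\begin{defn}
A \emph{grid} of degree $(k_1,\dots,k_n)$ consists of real numbers $t^i_0<\dots<t^i_{k_i}$ for $1\leq i\leq n$, called its \emph{cuts}. Let $\square=\prod_i[t^i_0,t^i_{k_i}]$, and let $r\colon\R^n\to\square$ be the nearest point projection. A \emph{bordism} on this grid is a compact subset $W\subseteq\square\times\R^N$ such that
\begin{enumerate}
\item $\widetilde W=(r\times\id)^{-1}(W)$ is an $n$-manifold in $\R^n\times\R^N$,
\item for some $\varepsilon>0$ and all $i,j$, the part of $\widetilde W$ where $|x_i-t^i_j|<\varepsilon$ is the product of an $(i-1)$-manifold $M^i_j\subseteq\R^{i-1}\times\R^N$ with $(t^i_j-\varepsilon,t^i_j+\varepsilon)\times\R^{n-i}$.
\end{enumerate}
We let $N$ increase through the inclusions $\R^N\subseteq\R^{N+1}$. The simplicial set $(\PBord_n^{\CAT})_{k_1,\dots,k_n}$ has as $l$-simplices the families of bordisms over $\Delta^l$, with continuously varying grid and uniform $N$ and $\varepsilon$. We require the families $\widetilde W$ and $M^i_j$ to be submersions over $\Delta^l$, in the sense that they are covered by continuous families of $\CAT$ charts. The face maps in the $n$ directions forget a cut and restrict $W$ to the new box.
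\end{defn}

A bordism is assembled from simpler pieces. Choose two consecutive cuts in each of the first $d$ directions and, if $d<n$, a cut $t^{d+1}_j$. The corresponding \emph{$d$-cell} is the part of $M^{d+1}_j$, or of $W$ if $d=n$, that lies over the chosen $d$-dimensional box. After rescaling, it is a compact $d$-manifold with corners in $I^d\times\R^N$. Near each face $x_i=0$ or $x_i=1$, it is the product of an $(i-1)$-cell with a cube, and we refer to these lower cells as its \emph{boundary}. Conversely, a grid and a collection of cells that match in this way determine a unique bordism, and the same holds for families.

\begin{lemma}\label{lem:cells}
The map sending a $d$-cell to its boundary is a Kan fibration. Its fiber over a given boundary is equivalent to $\coprod_WB\CAT_\partial(W)$. Here $W$ runs over the compact $d$-manifolds with that boundary, up to isomorphism relative to the boundary, and $\CAT_\partial(W)$ is the group of automorphisms that are the identity near the boundary.
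\end{lemma}

\begin{proof}
We use two standard facts. First, a proper submersion is a fiber bundle, and over a compact contractible polyhedron a trivialization near the boundary of the fibers extends to a trivialization of the whole family, after shrinking the neighborhood. For topological manifolds, see \cite[\S6]{Siebenmann} or \cite[Essay II, \S1]{KS}. Second, consider the embeddings $W\to I^d\times\R^\infty$ that are prescribed near the boundary and send the interior of $W$ over the interior of $I^d$. Any family of these over a subcomplex of a simplex extends to the simplex, also when the boundary condition varies: the conditions on the map to $I^d$ are convex, and one restores injectivity, and immersivity in the smooth case, by using additional coordinates of $\R^\infty$.

Suppose given a family of boundaries over $\Delta^l$ and a compatible family of $d$-cells over a horn. Applying the first fact by induction on the dimension, we trivialize the boundary cells over $\Delta^l$ in a way that respects their product structures. We then trivialize the $d$-cell over the horn compatibly. It thus extends to $\Delta^l$ as an abstract bundle, and its embedding extends by the second fact. This proves the first claim. By the same two facts, the fiber is a disjoint union of quotients of contractible complexes of embeddings by the free actions of the groups $\CAT_\partial(W)$.
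\end{proof}

\begin{prop}
The object $\PBord_n^{\CAT}$ is a commutative monoid in $n$-fold Segal spaces. Its $d$-morphisms are the $d$-cells, its identities are the cylinders, and composition is given by gluing.
\end{prop}

\begin{proof}
In each degree, $\PBord_n^{\CAT}$ is the product of the contractible space of grids with the space of matching collections of cells. The Segal maps are isomorphisms onto the strict fiber products. These are homotopy fiber products, since forgetting cells one at a time is a Kan fibration by Lemma~\ref{lem:cells}. If $k_i=0$, the cells do not depend on $k_{i+1},\dots,k_n$, which gives the constancy condition.

Taking the cylinder in direction $i$ commutes with the face maps in the other directions. Gluing on a cylinder is homotopic to the identity, by letting its length tend to zero. Hence cylinders are quasi-units.

Finally, for a finite set $S$, consider bordisms with a locally constant function to $S$. A partially defined map $S\to S'$ acts on these by relabeling, and by deleting the components on which it is undefined. The description in Lemma~\ref{lem:cells} shows that labeled bordisms are equivalent to $S$-tuples of bordisms. This is the commutative monoid structure.
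\end{proof}

Next, we add tangential structures. Restricting the vertical tangent bundle, or microbundle, of $\widetilde W$ to $W$ equips every family with a bundle of rank $n$. This is strictly compatible with all of the operations above, so the families form a diagram of spaces over $B\CAT(n)$.

\begin{defn}
For a map $B\to B\CAT(n)$, we let $\PBord_n^{\CAT,B}\to\PBord_n^{\CAT}$ be the map whose fiber over $W$ is the space $\Map_{/B\CAT(n)}(W,B)$ of \emph{$B$-structures}. We write $\Bord_n^{\CAT,B}$ for the completion. We omit $B$ if $B=B\CAT(n)$, we replace it by $\fr$ if $B=*$, and we usually omit $\Diff$.
\end{defn}

A bordism is the homotopy colimit of its pieces, and a cylinder is homotopy equivalent to its ends. Hence $\PBord_n^{\CAT,B}$ is again a commutative monoid in $n$-fold Segal spaces, functorially in $B$. In particular, $\rO(n)$ acts on $\Bord_n^{\fr}$ and $\Top(n)$ acts on $\Bord_n^{\Top,\fr}$. A smooth family is also a topological one, and the exponential map identifies its two tangent microbundles. This gives symmetric monoidal functors
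\[ u\colon\PBord_n^{\Diff,B}\longrightarrow\PBord_n^{\Top,B}, \]
natural in the space $B$ over $B\rO(n)$.

\subsection{Smoothing theory}\label{sec:smoothing}

We write $F_n=\Top(n)/\rO(n)$. We let $\cD_k^{\CAT}$ be the space of contractible $k$-cells that agree with $I^k\times\{0\}$ near the boundary. By the disc theorem, capping off identifies $\pi_0\cD_k^{\Diff}$ with the set of oriented homotopy $k$-spheres up to diffeomorphism, and it takes gluing to connected sum.

\begin{theorem}\label{thm:classical}
The following assertions hold.
\begin{enumerate}
\item The space $\cD_k^{\Top}$ is contractible for all $k\geq1$. The spaces $\cD_k^{\Diff}$ and $\PL(k)/\rO(k)$ are contractible for $k\leq3$.
\item Let $k\geq5$ and fix a smooth boundary. Taking tangent bundles gives an equivalence from the space of smooth $k$-cells with this boundary to the space of topological $k$-cells with a lift of the tangent microbundle to $B\rO(k)$, relative to the boundary. In particular, $\cD_k^{\Diff}\simeq\Omega^kF_k$.
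\item For $5\leq k\leq n$, the map $F_k\to F_n$ is bijective on $\pi_i$ for $i\leq k$.
\item For $n\geq4$, the space $\PL(n)/\rO(n)$ is $4$-connected and $\pi_3F_n\cong\Z/2$. For $n\geq5$, we have $\Top(n)/\PL(n)\simeq K(\Z/2,3)$.
\item Every smooth homotopy sphere of dimension $4$ or $5$ bounds a contractible smooth manifold.
\item There is an equivalence $B\Diff_\partial(D^4)\simeq\Omega^4(\PL(4)/\rO(4))$.
\end{enumerate}
\end{theorem}

The first claim of (i) combines the topological Poincar\'e conjecture \cite{Newman,FQ,MT} with the generalized Schoenflies theorem and the Alexander trick. The second follows from \cite{Smale,Hatcher,MT} and smoothing theory. Assertion (ii) is the main theorem of smoothing theory, see \cite[Essay V, \S\S2--3]{KS} and \cite[\S4]{BL}. For (iii) and (iv), see \cite[Essay V, \S5]{KS}, together with \cite{Cerf} and \cite[Theorem 8.7A]{FQ} in dimension four. Assertion (v) is the vanishing of $\Theta_4$ and $\Theta_5$ \cite{KM}. Assertion (vi) is Morlet's theorem, whose piecewise linear form holds in all dimensions \cite[\S4]{BL}.

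\section{Computation of the space of objects}\label{sec:main}

The goal of this section is the following result.

\begin{theorem}\label{thm:main}
There are equivalences of $E_\infty$-monoids, natural in $B$,
\begin{enumerate}
\item $\iota\Bord_n^{\Top,B}\simeq\Sym(\fib(B\to B\Top(n)))$ for all $n\geq 1$ and $B\to B\Top(n)$,
\item $\iota\Bord_n^{\Diff,B}\simeq\Sym(\fib(B\to B\PL(n)))$ for all $n\neq4$ and $B\to B\rO(n)$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:hcob}, we show that invertible bordisms are $h$-cobordisms. In Section~\ref{sec:reduction}, we use this to reduce to the component of a single point without tangential structure. We then compute this component for topological manifolds in Section~\ref{sec:top}, and for smooth manifolds in Section~\ref{sec:diff}.

\subsection{Invertible bordisms}\label{sec:hcob}

The following holds for both values of $\CAT$ and for every $B$.

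\begin{lemma}\label{lem:hcob}
If a $k$-morphism $W\colon M\to M'$ of $\PBord_n^{\CAT,B}$ is invertible, then the inclusions $M\to W$ and $M'\to W$ are homotopy equivalences.
\end{lemma}

\begin{proof}
We argue by descending induction on $k$. Let $W'\colon M'\to M$ be an inverse, and put $P=W\cup_{M'}W'$ and $Q=W'\cup_MW$.

We first show that both inclusions $M\to P$ are homotopy equivalences. If $k=n$, then $P$ is isomorphic to $M\times I$ relative to the boundary, and there is nothing to prove. If $k<n$, there is an invertible $(k+1)$-morphism $V\colon P\to M\times I$. The inclusions $P\to V\leftarrow M\times I$ are homotopy equivalences by induction. Each copy of $M$ in $P$ is joined to the corresponding copy in $M\times I$ by a cylindrical face of $V$, which gives the claim. In the same way, both inclusions $M'\to Q$ are homotopy equivalences.

Since $M'\to W'\to Q$ is a homotopy equivalence, the map $M'\to W'$ has a homotopy retraction. So does its homotopy pushout $W\to P$. This last map also has a homotopy section, because $M\to W\to P$ is a homotopy equivalence. Hence $W\to P$ is a homotopy equivalence, and therefore so is $M\to W$. Exchanging the roles of $P$ and $Q$ gives the result for $M'\to W$.
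\end{proof}

\begin{cor}\label{cor:contractible}
If $W$ is a multisimplex of $(\PBord_n^{\CAT,B})^\simeq$, then the inclusion of each face of $W$ is a homotopy equivalence. In particular, every component of $W$ is contractible.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:hcob} and induction on the dimension, every cell of $W$ is homotopy equivalent to each of its boundary cells via the inclusion. The parts of $W$ over the faces of the subdivided box are products of cells with cubes. They thus form a diagram of homotopy equivalences over a contractible poset, with homotopy colimit $W$. Its values at the vertices are finite sets.
\end{proof}

\subsection{Reduction to a single point}\label{sec:reduction}

By Lemma~\ref{lem:hcob}, equivalent objects have the same number of points. Let $\iota_1\Bord_n^{\CAT,B}\subseteq\iota\Bord_n^{\CAT,B}$ be the union of the components of the objects with exactly one point, and let $\cE^B$ be its preimage in $(\PBord_n^{\CAT,B})^\simeq$. By Corollary~\ref{cor:contractible}, the multisimplices of $\cE^B$ are those that are contractible manifolds. By Lemma~\ref{lem:iota}, the map $\cE^B\to\iota_1\Bord_n^{\CAT,B}$ is a Dwyer--Kan equivalence and exhibits its target as the colimit of $\cE^B$. We write $\cE$ when $B=B\CAT(n)$.

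\begin{prop}\label{prop:sym}
Disjoint union induces an equivalence $\Sym(\iota_1\Bord_n^{\CAT,B})\to\iota\Bord_n^{\CAT,B}$.
\end{prop}

\begin{proof}
We first show, by descending induction on $k$, that if an invertible $k$-morphism $W\colon M\to M'$ is a disjoint union $W_1\amalg W_2$, then $W_1$ is invertible. We use the notation of the proof of Lemma~\ref{lem:hcob}. By that lemma, the decomposition of $M'$ extends uniquely to $W'$, and hence to $P$. Since $P$ is equivalent to $M\times I$, the two copies of any component of $M$ lie in the same component of $P$. So $W'$ induces the original decomposition on $M$, and $Q$ decomposes as well. The equivalences from $P$ to $M\times I$ and from $Q$ to $M'\times I$ then decompose accordingly. If $k=n$, they are paths of $n$-morphisms, which restrict to the first summands. If $k<n$, they are invertible $(k+1)$-morphisms, whose first summands are invertible by induction. In both cases, $W_1'$ is an inverse of $W_1$.

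Conversely, disjoint unions of invertible morphisms are invertible. By Corollary~\ref{cor:contractible}, a multisimplex of $(\PBord_n^{\CAT,B})^\simeq$ with $r$ ordered components is therefore the same as a point of $(\cE^B)^r$. Hence $\Sym(\cE^B)\to(\PBord_n^{\CAT,B})^\simeq$ is an equivalence in each degree. We conclude by taking colimits over $(\Delta^{\mathrm{op}})^n$, since $\Sym$ preserves sifted colimits.
\end{proof}

\begin{prop}\label{prop:structures}
The tangent bundle defines a map $\iota_1\Bord_n^{\CAT}\to B\CAT(n)$, and there are equivalences, natural in $B$,
\[ \cE^B\simeq\cE\times_{B\CAT(n)}B,\qquad \iota_1\Bord_n^{\CAT,B}\simeq\iota_1\Bord_n^{\CAT}\times_{B\CAT(n)}B. \]
\end{prop}

\begin{proof}
The families in $\cE$ form a diagram of contractible spaces over $B\CAT(n)$. Such a diagram is the same as a map $\cE\to B\CAT(n)$, and this map factors through the colimit $\iota_1\Bord_n^{\CAT}$. For contractible $W$, the space of $B$-structures is the fiber of $B$ over the resulting point. Hence the preimage of $\cE$ in $\PBord_n^{\CAT,B}$ is $\cE\times_{B\CAT(n)}B$.

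By Lemma~\ref{lem:iota}~(iii), this preimage is Dwyer--Kan equivalent to the space $\iota_1\Bord_n^{\CAT}\times_{B\CAT(n)}B$. In particular, all its morphisms are invertible, so it is contained in $\cE^B$. The reverse inclusion holds because forgetting the $B$-structure preserves invertibility.
\end{proof}

The one-point objects of $\PBord_n^{\CAT}$ form a contractible space, in which we fix the point $\pt=\{0\}$. Thus $\iota_1\Bord_n^{\CAT}$ is connected. By Corollary~\ref{cor:contractible}, the space $\Aut^k(\pt)$ is a union of components of $\cD_k^{\CAT}$.

\subsection{Topological manifolds}\label{sec:top}

We can now prove the first half of the theorem.

\begin{prop}\label{prop:top}
The space $\iota_1\Bord_n^{\Top}$ is contractible. Consequently, there is a natural equivalence $\iota_1\Bord_n^{\Top,B}\simeq\fib(B\to B\Top(n))$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:classical}~(i), the space $\Aut^k(\pt)=\cD_k^{\Top}$ is contractible for $1\leq k\leq n$. So all homotopy groups vanish by Lemma~\ref{lem:iota}~(ii). The second claim follows from Proposition~\ref{prop:structures}.
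\end{proof}

Together with Proposition~\ref{prop:sym}, this proves Theorem~\ref{thm:main}~(i).

\subsection{Smooth manifolds}\label{sec:diff}

The topological computation supplies a target for the smooth one.

\begin{notation}\label{not:gamma}
We write $X_n=\iota_1\Bord_n^{\Diff}$. For $B=B\rO(n)$, the functor $u$ induces a map over $B\rO(n)$
\[ \gamma\colon X_n\longrightarrow\iota_1\Bord_n^{\Top,B\rO(n)}\simeq F_n. \]
By the naturality in Proposition~\ref{prop:structures}, the map induced by $u$ for a general $B\to B\rO(n)$ is the base change $\gamma\times_{B\rO(n)}B$.
\end{notation}

We determine the homotopy groups of $X_n$, starting with the low degrees.

\begin{lemma}\label{lem:low}
The space $X_n$ is contractible for $n\leq3$, it is $3$-connected for $n=4$, and it is $4$-connected for $n\geq5$.
\end{lemma}

\begin{proof}
For $k\leq\min(3,n)$, the space $\Aut^k(\pt)=\cD_k^{\Diff}$ is contractible by Theorem~\ref{thm:classical}~(i). In view of Lemma~\ref{lem:iota}~(ii), it remains to show that, for $n\geq5$, every $W\in\cD_4^{\Diff}$ is equivalent to the identity $4$-morphism.

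The boundary of a $5$-morphism from $W$ to the identity is, after rounding corners, the homotopy $4$-sphere $W\cup D^4$. By Theorem~\ref{thm:classical}~(v) and Lemma~\ref{lem:cells}, there is such a $5$-morphism $V$ that is contractible. Let $\overline V$ be its reflection in the fifth direction. The two composites of $V$ and $\overline V$ are contractible, as are the corresponding identities, and their boundaries are homotopy $4$-spheres.

Now two compact contractible smooth $5$-manifolds whose boundary is the same homotopy sphere are diffeomorphic relative to it. Indeed, their union is a homotopy $5$-sphere, so it bounds a contractible $6$-manifold by Theorem~\ref{thm:classical}~(v). This is a simply connected $h$-cobordism between them relative to the boundary, and so it is a product by the $h$-cobordism theorem. By Lemma~\ref{lem:cells}, both composites therefore lie in the components of the identities, and $V$ is invertible.
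\end{proof}

\begin{lemma}\label{lem:high}
Let $5\leq k\leq n$. Then $\Aut^k(\pt)=\cD_k^{\Diff}$, and the composite
\[ \cD_k^{\Diff}\longrightarrow\Omega^kX_n\xrightarrow{\ \Omega^k\gamma\ }\Omega^kF_n \]
is bijective on $\pi_0$. For $k=n$, it is an equivalence.
\end{lemma}

\begin{proof}
The equivalence $\cD_k^{\Diff}\simeq\Omega^kF_k$ of Theorem~\ref{thm:classical}~(ii) takes gluing to concatenation of loops. So $\pi_0\cD_k^{\Diff}$ is a group under composition, and all its elements are invertible $k$-morphisms.

Let $Y_k$ be the space $\Aut^k(\pt)$ formed in $\PBord_n^{\Top,B\rO(n)}$. By naturality, our composite factors as
\[ \cD_k^{\Diff}\xrightarrow{\ u\ }Y_k\longrightarrow\Omega^k\iota_1\Bord_n^{\Top,B\rO(n)}\simeq\Omega^kF_n. \]
By Proposition~\ref{prop:structures}, the second map is a base change of $\cD_k^{\Top}\to\Omega^k\iota_1\Bord_n^{\Top}$. This is a map between contractible spaces, so the second map is an equivalence.

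By the same proposition, a point of $Y_k$ consists of a manifold $W\in\cD_k^{\Top}$ and a lift to $B\rO(n)$ of its tangent microbundle, stabilized to rank $n$, which is standard on the boundary. The map $u$ sends a smooth $W$ to the lift given by $TW\oplus\R^{n-k}$. As $\cD_k^{\Top}$ is contractible, $Y_k$ is the space of such lifts for $W=I^k$, and $u$ is identified with the stabilization
\[ \cD_k^{\Diff}\simeq\Omega^kF_k\longrightarrow\Omega^kF_n. \]
This is an equivalence for $k=n$, and it is bijective on $\pi_0$ by Theorem~\ref{thm:classical}~(iii).
\end{proof}

\begin{prop}\label{prop:X}
For $n\neq4$, there is an equivalence $X_n\simeq\PL(n)/\rO(n)$ over $F_n$, and hence over $B\rO(n)$.
\end{prop}

\begin{proof}
For $n\leq3$, both spaces are contractible. Let $n\geq5$. For $5\leq k<n$, consider the maps
\[ \pi_0\cD_k^{\Diff}\longrightarrow\pi_kX_n\longrightarrow\pi_kF_n. \]
The first is surjective by Lemma~\ref{lem:iota}~(ii), and the composite is bijective by Lemma~\ref{lem:high}. Hence the second is bijective. By the same two lemmas, $\Omega^n\gamma$ is an equivalence. Thus $\gamma$ is bijective on $\pi_k$ for all $k\geq5$. By Lemma~\ref{lem:low}, it exhibits $X_n$ as the $4$-connected cover of $F_n$.

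On the other hand, there is a fiber sequence $\PL(n)/\rO(n)\to F_n\to\Top(n)/\PL(n)$. By Theorem~\ref{thm:classical}~(iv), it exhibits $\PL(n)/\rO(n)$ as the $4$-connected cover of $F_n$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(ii)]
By Propositions~\ref{prop:structures} and~\ref{prop:X}, we have
\[ \iota_1\Bord_n^B\simeq\PL(n)/\rO(n)\times_{B\rO(n)}B\simeq\fib(B\to B\PL(n)). \]
We conclude by Proposition~\ref{prop:sym}.
\end{proof}

\section{Dimension four}

In this section, we treat the remaining dimension. Recall that the \emph{smooth Schoenflies conjecture} asserts that both sides of a smoothly embedded $S^3\subseteq S^4$ are diffeomorphic to $D^4$. Its reformulation in terms of invertible homotopy spheres is classical, and we include the short argument.

\begin{theorem}\label{thm:four}
For every $B\to B\rO(4)$, we have $\iota\Bord_4^B\simeq\Sym(B\times_{B\rO(4)}X_4)$. The space $X_4$ is $3$-connected, and
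\[ \pi_4X_4\cong\mathfrak S,\qquad\pi_kX_4\cong\pi_{k-5}\Diff_\partial(D^4)\cong\pi_k(\PL(4)/\rO(4))\quad\text{for }k\geq5. \]
It has the homotopy groups of $\PL(4)/\rO(4)$ if and only if the smooth Schoenflies conjecture holds.
\end{theorem}

\begin{proof}
The first two claims follow from Propositions~\ref{prop:sym} and~\ref{prop:structures} and Lemma~\ref{lem:low}. By Lemma~\ref{lem:iota}~(ii), we have $\Omega^4X_4\simeq\Aut^4(\pt)$. This space consists of the components of $\cD_4^{\Diff}$ that are units for gluing, so its group of components is $\mathfrak S$. Its identity component is $B\Diff_\partial(D^4)$ by Lemma~\ref{lem:cells}. Together with Theorem~\ref{thm:classical}~(vi), this gives the homotopy groups.

Since $\PL(4)/\rO(4)$ is $4$-connected, it remains to show that $\mathfrak S=0$ if and only if the Schoenflies conjecture holds. Let $W$ and $W'$ be the sides of a smooth $S^3\subseteq S^4$. Capping them off gives two homotopy spheres with connected sum $S^4$. If $\mathfrak S=0$, both are standard, and so $W$ and $W'$ are discs by the disc theorem. Conversely, if $\Sigma\mathbin{\#}\Sigma'\cong S^4$, then the complement of an open disc in $\Sigma$ is a side of a smooth $S^3\subseteq S^4$. If the conjecture holds, $\Sigma$ is thus a union of two discs, and it is standard by Cerf's theorem \cite{Cerf}.
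\end{proof}

\section{Applications}

We end with two consequences for the cobordism hypothesis. In Section~\ref{sec:topCH}, we show that its topological analogue is false. In Section~\ref{sec:aut}, we deduce from its smooth version that the symmetries of the framed bordism category form the group $\PL(n)$.

We say that a symmetric monoidal $(\infty,n)$-category $\mathcal B$ is \emph{freely generated} by a fully dualizable object $b$ if, for every symmetric monoidal $(\infty,n)$-category $\cC$, evaluation at $b$ identifies $\Map^\otimes(\mathcal B,\cC)$ with the union of the components of $\iota\cC$ consisting of fully dualizable objects. The standard framed point $\pt$ is fully dualizable in $\Bord_n^{\fr}$ \cite[\S2.3]{LurieTFT}, and hence so is its image in $\Bord_n^{\Top,\fr}$. The \emph{cobordism hypothesis} \cite[Theorem 2.4.6]{LurieTFT} asserts that $\Bord_n^{\fr}$ is freely generated by $\pt$.

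\subsection{The cobordism hypothesis for topological manifolds}\label{sec:topCH}

The existence of $4$-manifolds without handle decompositions suggests that the topological analogue should fail for $n=4$. Our computation gives an obstruction that persists in all higher dimensions.

\begin{theorem}\label{thm:topCH}
For $n\geq4$, the category $\Bord_n^{\Top,\fr}$ is not freely generated by $\pt$.
\end{theorem}

\begin{proof}
Suppose that it is. Then there is a symmetric monoidal functor $v\colon\Bord_n^{\Top,\fr}\to\Bord_n^{\fr}$ with $v(\pt)\simeq\pt$, and $uv$ is equivalent to the identity. Hence the map
\[ \iota_1\Bord_n^{\fr}\longrightarrow\iota_1\Bord_n^{\Top,\fr}\simeq\Top(n) \]
induced by $u$ is surjective on $\pi_3$. The projection $\Top(n)\to F_n$ is also surjective on $\pi_3$, because $\pi_2\rO(n)=0$. By Notation~\ref{not:gamma}, the composite of these two maps factors through $X_n$, which is $3$-connected by Lemma~\ref{lem:low}. So $\pi_3F_n=0$, in contradiction with Theorem~\ref{thm:classical}~(iv).
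\end{proof}

The difference between the two categories comes entirely from morphisms of dimension at most four.

\begin{prop}
Let $n\geq5$ and $B\to B\rO(n)$. For any two parallel $4$-morphisms of $\PBord_n^B$, the functor $u$ induces a Dwyer--Kan equivalence on the $(n-5)$-fold Segal spaces of $5$-morphisms between them.
\end{prop}

\begin{proof}
We show, by descending induction on $k\geq5$, that $u$ induces a Dwyer--Kan equivalence on $k$-morphisms with any given smooth boundary. A $B$-structure on a topological $k$-cell $W$ consists of a lift of its stabilized tangent microbundle to $B\rO(n)$, followed by a lift to $B$. For $k=n$, the claim is therefore Theorem~\ref{thm:classical}~(ii).

For $k<n$, only essential surjectivity remains to be checked. The fiber of $F_k\to F_n$ is $(k-1)$-connected by Theorem~\ref{thm:classical}~(iii), and $(W,\partial W)$ has homotopy dimension at most $k$. So the lift to $B\rO(n)$ comes from a lift of the tangent microbundle to $B\rO(k)$, relative to the boundary. By Theorem~\ref{thm:classical}~(ii), this lift comes from a smooth $k$-cell.
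\end{proof}

\subsection{Automorphisms of the framed bordism category}\label{sec:aut}

Finally, we identify the group of symmetric monoidal automorphisms $A_n=\Aut^\otimes(\Bord_n^{\fr})$. The action of $\rO(n)$ gives a homomorphism $\rO(n)\to A_n$.

\begin{theorem}\label{thm:aut}
Assume the cobordism hypothesis in dimension $n$. Then $A_n/\rO(n)\simeq X_n$. If $n\neq4$, there is an equivalence $BA_n\simeq B\PL(n)$ under $B\rO(n)$.
\end{theorem}

\begin{proof}
By hypothesis, evaluation at $\pt$ is an $\rO(n)$-equivariant inclusion of components $A_n\to\iota\Bord_n^{\fr}$. By Proposition~\ref{prop:structures}, the space $\iota_1\Bord_n^{\fr}$ is the fiber of $X_n\to B\rO(n)$, with its natural action. As $X_n$ is simply connected, the orbit map $\rO(n)\to\iota_1\Bord_n^{\fr}$ is bijective on $\pi_0$. So the image of $A_n$ contains $\iota_1\Bord_n^{\fr}$. Conversely, $\pi_0\iota\Bord_n^{\fr}$ is the free commutative monoid on $\pi_0\iota_1\Bord_n^{\fr}$ by Proposition~\ref{prop:sym}, and an automorphism must permute its generators. Hence
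\[ A_n\simeq\iota_1\Bord_n^{\fr}\qquad\text{and}\qquad A_n/\rO(n)\simeq X_n. \]
For $n\leq3$, this shows that $\rO(n)\to A_n$ is an equivalence, as is $\rO(n)\to\PL(n)$.

Let $n\geq5$. The groups $\Top(n)$ and $A_n$ act by postcomposition and precomposition on the space $\Map^\otimes(\Bord_n^{\fr},\Bord_n^{\Top,\fr})$. Let $P$ be the union of its components that meet the $\Top(n)$-orbit of $u$. The action of $A_n$ preserves $P$, since $u$ is $\rO(n)$-equivariant and every component of $A_n$ meets $\rO(n)$. By hypothesis, evaluation at $\pt$ is an inclusion of components $P\to\iota\Bord_n^{\Top,\fr}$. By Proposition~\ref{prop:top}, the orbit map $\Top(n)\to\iota_1\Bord_n^{\Top,\fr}$ is an equivalence. Therefore $P$ is a $\Top(n)$-torsor, and we obtain a map
\[ \rho\colon BA_n\simeq P_{h(\Top(n)\times A_n)}\longrightarrow B\Top(n). \]
The $\rO(n)$-equivariance of $u$ makes it a homotopy fixed point of $P$ for the diagonal homomorphism $\rO(n)\to\Top(n)\times A_n$. This identifies the composite $B\rO(n)\to BA_n\to B\Top(n)$ with the standard map.

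On loop spaces, $\rho$ sends $\varphi$ to $u\varphi(\pt)$, so it is the map $\iota_1\Bord_n^{\fr}\to\iota_1\Bord_n^{\Top,\fr}$ induced by $u$. This is a base change of $\gamma$, whose fiber is $\Omega(\Top(n)/\PL(n))\simeq K(\Z/2,2)$ by Proposition~\ref{prop:X}. In particular, $\Omega\rho$ is surjective on $\pi_0$, and the fiber of $\rho$ is a $K(\Z/2,3)$. On the other hand, the fiber of $B\rO(n)\to BA_n$ is the $4$-connected space $X_n$.

We have thus factored $B\rO(n)\to B\Top(n)$ into a map with $3$-connected fibers followed by a map with $3$-truncated fibers. By Theorem~\ref{thm:classical}~(iv), the factorization through $B\PL(n)$ has the same two properties. Such a Moore--Postnikov factorization is unique, and so $BA_n\simeq B\PL(n)$ under $B\rO(n)$.
\end{proof}

\end{document}
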